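# Submodular minimization and cutting planes with a soft norm

Claude

*Autonomous unpublished manuscript*

Strongly polynomial algorithms
Oracle complexity
Spliced utility

ABSTRACT

We study a cutting-plane method in which constraints are soft. Adapting an idea of Mork, Harang, Trønnes, and Bjerketvedt (2022), we give the slack of each constraint a utility function whose curvature drops discontinuously at a norm, and we query the point that maximizes total utility. With this method we minimize a submodular function on $n$ elements using $O(n^2\log n)$ function evaluations and $O(n^3\log^2 n)$ further operations. The algorithm is deterministic and strongly polynomial. Both counts improve the best strongly polynomial bounds known to us by a factor of nearly $n$, and $O(n^2\log n)$ evaluations had previously been attained only in exponential time. The same method solves convex feasibility problems with the optimal order of oracle queries and an average of $O(n^2)$ operations per query, without randomization or fast matrix multiplication.

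# 1. Introduction

This paper asks how many evaluations an efficient algorithm needs to minimize a submodular function. A real function $f$ on the subsets of an $n$-element set $V$ is submodular if
$$f(X)+f(Y)\ge f(X\cup Y)+f(X\cap Y)\quad\text{for all }X,Y\subseteq V.$$
The cut function of a network is one example, and the net cost of a set of complementary projects is another. The algorithm learns about $f$ only by evaluating it. It is strongly polynomial if the number of evaluations, arithmetic operations, and comparisons is polynomial in $n$ alone, and if, for rational $f$, all numbers that arise have polynomial size.

Our main finding is the following.

**Result 1.** *A deterministic, strongly polynomial algorithm finds a minimizer of any submodular function on $n\ge2$ elements with $O(n^2\log n)$ evaluations and $O(n^3\log^2 n)$ further arithmetic operations and comparisons.*

The method behind it also applies to a convex set $K$ given by a separation oracle. At a point $x$, such an oracle either confirms that $x\in K$ or returns $v\neq0$ with $v\cdot(y-x)\ge0$ for all $y\in K$.

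**Result 2.** *If $K\subseteq[-R,R]^n$ contains a Euclidean ball of radius $r$, a deterministic algorithm finds a point of $K$ with $O(n\log(2R/r))$ queries, $O(n^3\log(2R/r))$ real arithmetic operations including square roots, and $O(n^2)$ stored numbers. It does not use fast matrix multiplication.*

Grötschel, Lovász, and Schrijver (1988) obtained the first strongly polynomial algorithm for submodular minimization from the ellipsoid method. Combinatorial algorithms followed in Schrijver (2000), Iwata, Fleischer, and Fujishige (2001), and Orlin (2009). Lee, Sidford, and Wong (2015) returned to cutting planes. They need $O(n^2\log nM)$ evaluations when $f$ takes integer values bounded by $M$, but $O(n^3\log^2n)$ in the strongly polynomial case. Dadush, Végh, and Zambelli (2021) reached the latter bound by a simpler route.

Jiang (2022) used lattice reduction to lower the count to $O(n^3\log\log n/\log n)$, and showed that $O(n^2\log n)$ evaluations suffice if exponential time is allowed. Jiang, Lee, Song, and Zhang (2024) combined $O(n^3\log n)$ evaluations with $O(n^4\log n)$ operations. This work left open whether a nearly quadratic number of evaluations is possible in strongly polynomial time. Result 1 shows that it is.

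For convex feasibility, order $n\log(R/r)$ queries are necessary (Nemirovski and Yudin, 1983). The ellipsoid method spends only $O(n^2)$ operations per query, but its query count is quadratic in $n$. Vaidya (1996) needs $O(n\log(nR/r))$ queries, each at the cost of a matrix multiplication. Lee, Sidford, and Wong (op. cit.) brought that cost down to $n^2$ times logarithmic factors by randomization. Jiang, Lee, Song, and Wong (2020) reached $O(n^2)$ with randomization and fast rectangular matrix multiplication. Result 2 dispenses with both and removes the factor $n$ inside the logarithm.

Vaidya's method and its successors treat every constraint as a hard bound, enforced by a barrier that is infinite at zero slack. The curvature of a barrier changes whenever the query point moves, and keeping track of it is expensive.

We take our remedy from the theory of consumption. Mork, Harang, Trønnes, and Bjerketvedt (2022) replace the hard lower bound of habit models by a soft norm. They splice two utility functions so that a shortfall has finite cost, marginal utility is continuous, and curvature jumps down at the norm. We do the same with the slack of a constraint, using quadratic pieces. Curvature then changes only when a cut is added or a splice occurs, and each change has rank one. We add a ratchet: once the flatter piece is reached, it stays in force. This keeps the number of splices small.

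Several other ingredients have precedents.

- Rank-one updates analyzed through a determinant are familiar from Hazan, Agarwal, and Kale (2007).
- Spliced quadratic losses appear in Huber (1964) and, for online portfolios, in Zimmert, Agarwal, and Kale (2022) and arXiv:2612.38058.
- Scaling a cut by the current curvature follows Vaidya. Atkinson and Vaidya (1995) revisit a constraint when its slack has doubled.
- Learning implications between elements and merging equivalent elements is the strategy of Iwata, Fleischer, and Fujishige and of Lee, Sidford, and Wong. Our way of finding implications is an approximate version of a procedure of Bixby, Cunningham, and Topkis (1985).
- Carrying one potential through all reductions of dimension is central to Jiang (2022).

Section 2 sets up the model and derives its properties. Section 3 applies it to submodular functions and bounds the number of evaluations. Section 4 compares the outcome with earlier work, counts the remaining operations, and derives Result 2 from a calculation in the Appendix. Section 5 concludes.

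# 2. The Model

A planner chooses a point in $\mathbb R^n$ subject to a growing list of soft constraints. Constraint $j$ has a slack $z_j(y)$, which is an affine function with gradient $a_j\ne0$. The planner would like the slacks to be positive but may let them be negative.

## 2.1. Spliced utility of slack

We begin with the utility $bc-c^2/2$ for a slack $c$. Its marginal utility $b-c$ will serve as a multiplier for the constraint and must therefore stay positive. Quadratic utility fails in this respect, because it is satiated at $c=b$.

Suppose that the slack has risen to a level $\nu$, which we take as the norm, and let $w=b-\nu$. We splice on a piece with one quarter of the curvature:
$$u(c)=\begin{cases}bc-\tfrac12c^2,&c\le\nu,\\[2pt] \left(w+\tfrac14\nu\right)c-\tfrac18c^2+\tfrac38\nu^2,&c\ge\nu.\end{cases}\tag{1}$$
The two pieces have the same value and the same slope $w$ at $\nu$.

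From then on we use the upper piece for all $c$ and drop its constant $\frac38\nu^2$. In terms of the halved slack $c/2$, it has the original form. A *splice* of constraint $j$ is thus the replacement
$$z_j\leftarrow\tfrac12z_j,\qquad b_j\leftarrow2w+\tfrac12\nu=\tfrac12b_j+\tfrac32w.\tag{2}$$
In the new units, marginal utility at the norm is $2w$.

## 2.2. Dynamic setup

Constraint $j$ has a mass $\mu_j$, equal to 50 if it is present at the start and to 1 if it is added later. For a fixed $\lambda\in\{0,1\}$, welfare is
$$W(y)=\sum_j\mu_j\left(b_jz_j(y)-\tfrac12z_j(y)^2\right)-\tfrac\lambda2\|y\|^2.\tag{3}$$
Its curvature matrix is
$$H=\lambda\,\mathrm{Id}+\sum_j\mu_ja_ja_j^\top.\tag{4}$$
We require $H$ to be positive definite at the start. It remains so when gradients are added or halved.

Let $x$ be the maximizer of $W$, and let $w_j=b_j-z_j(x)$. The first-order condition is
$$\sum_j\mu_jw_ja_j=\lambda x.\tag{5}$$
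Any initial constraints will have $b_j=1$ and $w_j=\frac12$.

To *insert a cut*, we take a vector $a\ne0$ with $q=a^\top H^{-1}a\le\frac1{35}$ and proceed in three steps.

1. Add the constraint $z(y)=a\cdot(y-x)$, with $b=1$.
2. Move $x$ to the new maximizer of $W$.
3. Splice every constraint that now has $w_j<\frac12$, at the norm $\nu=z_j(x)$.

A splice leaves the gradient of $W$ at $x$ unchanged, so step 3 does not move $x$.

## 2.3. Analytical properties

After step 1, welfare at the old point $x$ has its old value, gradient $a$, and curvature matrix $H^+=H+aa^\top$. Step 2 therefore moves $x$ by $\Delta=(H^+)^{-1}a$ and raises maximal welfare by $\pi/2$, where
$$\pi=\Delta^\top H^+\Delta=\frac q{1+q}\le\frac1{36}.$$
Since $\mu_j\ge1$, it follows that $|a_j\cdot\Delta|\le\frac16$ for every $j$.

We first show that, after every insertion,
$$w_j\ge\tfrac12,\qquad1\le b_j\le\tfrac32\qquad\text{for all }j.\tag{6}$$
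This holds initially, and a new constraint enters with $w=b=1$. Step 2 lowers each $w_j$ by at most $\frac16$. A constraint that is spliced thus has $\frac13\le w_j<\frac12$. Its new marginal utility is at least $\frac23$, and by (2) its new $b_j$ lies in $[1,\frac32]$. This proves (6).

At a splice we have $\nu=b_j-w_j>\frac12$. Dropping the constant in (1) then lowers maximal welfare by $\frac38\mu_j\nu^2\ge\frac3{32}\mu_j$. Let $\Pi$ be the sum of the numbers $\pi$ over all cuts so far. Let $D$ be the sum of $\mu_j$ over all splices, counted with repetition. If $W_0$ is initial maximal welfare, then
$$W(x)\le W_0+\tfrac12\Pi-\tfrac3{32}D.$$

By (5), $\sum_j\mu_jw_jz_j(y)=\sum_j\mu_jw_jz_j(x)+\lambda x\cdot(y-x)$. We also have
$$W(x)=\sum_j\mu_j\left(w_jz_j(x)+\tfrac12z_j(x)^2\right)-\tfrac\lambda2\|x\|^2.$$
Combining these three relations gives a budget inequality, valid for every $y\in\mathbb R^n$:
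$$\sum_j\mu_jw_jz_j(y)+\tfrac12\sum_j\mu_jz_j(x)^2+\tfrac\lambda2\|y-x\|^2+\tfrac3{32}D\;\le\;W_0+\tfrac12\Pi+\tfrac\lambda2\|y\|^2.\tag{7}$$
If $y$ satisfies all the constraints, every term on the left is nonnegative.

The last property is that curvature accumulates despite the splices. If $H_0$ is the initial matrix, then
$$\ln\det H\ge\ln\det H_0+\Pi-\tfrac1{36}D.\tag{8}$$
To see this, let $G_t$ be the matrix (4) formed from the initial constraints and the first $t$ cuts, all with their *present* gradients. The last of these matrices is $H$.

By the Cauchy–Binet formula, halving one gradient divides the determinant by at most 4. If the initial constraints have been spliced $k_0$ times in all, then $\det G_0\ge4^{-k_0}\det H_0$.

Because of the ratchet, gradients only shrink. Hence $G_{t-1}$ is at most, in the semidefinite order, the matrix $H$ just before cut $t$ was inserted. If cut $t$ has never been spliced, it follows that
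$$\ln\frac{\det G_t}{\det G_{t-1}}=\ln\left(1+a_t^\top G_{t-1}^{-1}a_t\right)\ge\ln(1+q_t)\ge\pi_t.$$
If it has been spliced, the left side is at least $0\ge\pi_t-\frac1{36}$. At most $D-50k_0$ cuts have been spliced, and $\ln4<\frac{50}{36}$. Summing over $t$ proves (8).

# 3. Submodular Minimization

We now run the model in $\mathbb R^V$ with $\lambda=1$ and no initial constraints. Thus $x=0$ at the start, $W_0=0$, $H_0=\mathrm{Id}$, and all masses are 1. Write $\mathbf 1_X$ for the indicator vector of $X$. A cut is *valid* if its slack is nonnegative at $\mathbf 1_S$ for every minimizer $S$ of $f$. We will insert only valid cuts.

To *scale* a direction $v\ne0$, we multiply $v/\|v\|_\infty$ by the power of two that gives a vector $a$ with $\frac1{140}<a^\top H^{-1}a\le\frac1{35}$. Every scaled cut has $\pi>\frac1{141}$. Put
$$L=\lceil\log_22n\rceil,\qquad N=10^5\,nL.$$
We will show that the algorithm stops before it has inserted $N$ cuts. The estimates below refer to any moment at which it has inserted $t\le N$ of them.

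Let $y=\mathbf 1_S$ for a minimizer $S$. The right side of (7) is at most $N/72+n/2\le N/36$. Using (6), we obtain
$$\sum_jz_j(y)\le\frac N{18},\qquad\sum_jz_j(x)^2+\|y-x\|^2\le\frac N{18}.$$
Since $w_j\le\frac32+|z_j(x)|$, the Cauchy–Schwarz inequality and (7) give
$$\sum_jw_j\le2N,\qquad\|x\|_1\le N,\qquad D\le N.\tag{9}$$
Moreover,
$$(y-x)^\top H(y-x)=\|y-x\|^2+\sum_j\big(z_j(y)-z_j(x)\big)^2\le N^2.$$
Thus every scaled vector $a$, whether or not we insert it, satisfies
$$a\cdot(\mathbf 1_S-x)\le N\quad\text{for every minimizer }S.\tag{10}$$
Splices only halve slacks, so an inserted cut keeps $z_j(\mathbf 1_S)\le N$ ever after.

Finally, (7) gives $D\le\frac{16}3(\Pi+n)$. Together with (8), this yields
$$\ln\det H\ge\tfrac{23}{27}\Pi-\tfrac4{27}n\ge\frac t{166}-n.\tag{11}$$
It therefore suffices to choose cuts whose scaled gradients are bounded by a polynomial in $n$, whatever the values of $f$.

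## 3.1. Two kinds of cuts

We maintain a partition of $V$ into *classes*: a set $I$, a set $O$, and a number of nonempty *free blocks*. Each free block has one representative element. A set is *admissible* if it is the union of $I$ and some free blocks.

Initially, $I$ and $O$ are empty and the free blocks are singletons. The partition changes only by merging a free block with another class, so the admissible family only shrinks. We will ensure that every minimizer remains admissible.

To each class we attach an affine function $\chi$. It is the constant 1 for $I$, the constant 0 for $O$, and $y\mapsto y_i$ for a free block with representative $i$.

A *comparison* is a nonconstant difference $\varphi=\chi'-\chi$ of two such functions for which
$$\varphi(x)\le0\quad\text{and}\quad\varphi(\mathbf 1_S)\ge0\text{ for every minimizer }S.$$
Scale $\nabla\varphi$ to $a=\alpha\nabla\varphi$. By (10),
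$$0\le\alpha\varphi(\mathbf 1_S)\le a\cdot(\mathbf 1_S-x)\le N.$$
The cut is therefore valid. If $\alpha>N$, the integer $\varphi(\mathbf 1_S)$ must be zero for every minimizer, and the two classes can be merged. To *use* a comparison means to insert its cut if $\alpha\le N$, and otherwise to merge the two classes without inserting anything.

The second kind of cut comes from the greedy construction of Edmonds (1970) and Lovász (1983). Suppose that all representatives have coordinates in $(0,1)$. Order the free blocks $C_1,\dots,C_k$ so that these coordinates satisfy $\xi_1\ge\dots\ge\xi_k$. Let $X_l=I\cup C_1\cup\dots\cup C_l$ for $0\le l\le k$.

Let $g$ be the vector with entry $f(X_l)-f(X_{l-1})$ at the representative of $C_l$ and zeros elsewhere. For admissible $X$, put
$$h(X)=f(X)-f(I)-g\cdot\mathbf 1_X.\tag{12}$$
This function is submodular and vanishes on each $X_l$. It is also nonnegative. Indeed, if $C_l\subseteq X$, submodularity gives
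$$f(X\cap X_l)-f(X\cap X_{l-1})\ge f(X_l)-f(X_{l-1}),$$
and the left sides sum to $f(X)-f(I)$.

With $\xi_0=1$ and $\xi_{k+1}=0$, we have
$$f(I)+g\cdot x=\sum_{l=0}^k(\xi_l-\xi_{l+1})f(X_l)\ge\min f.$$
Hence $0\le h(S)\le g\cdot(x-\mathbf 1_S)$ for every minimizer $S$. If $g\ne0$, scaling $-g$ gives a valid *greedy cut*.

For each greedy cut $j$ we store its vector $g_j$, its ordered partition, and the value $f(I)$ at that time. These determine its function $h_j$. We write its present gradient as $a_j=-\alpha_jg_j$, where $\alpha_j>0$. Since $z_j(\mathbf 1_S)\le N$,
$$h_j(S)\le N/\alpha_j\quad\text{for every minimizer }S.\tag{13}$$

## 3.2. Learning from earlier cuts

Before inserting a new greedy cut, we test its chain $X_0,\dots,X_k$ against the old greedy cuts:
$$h_j(X_l)\le n^2N/\alpha_j\quad\text{for every greedy cut }j\text{ and every }l.\tag{14}$$
The test needs no further evaluations. We now show that, if it fails, fewer than $2n$ evaluations produce a comparison.

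Suppose that it fails for $j$ and $X=X_l$. Write $h=h_j$ and $\tau=N/\alpha_j$. Label the blocks that were free when cut $j$ was made by $1,2,\dots$ in their greedy order. We identify the sets that were admissible then with sets of labels, and write $[i]=\{1,\dots,i\}$, so that $h([i])=0$. Because $h$ is submodular and nonnegative,
$$h(A\cup A')\le h(A)+h(A'),\qquad h(A\cap A')\le h(A)+h(A').\tag{15}$$

Since $h(X)>n^2\tau$ and $h(\emptyset)=0$, at most $n$ evaluations find a label $i$ with
$$h(X\cap[i])>h(X\cap[i-1])+n\tau.\tag{16}$$
Necessarily $i\in X$.

Start from $A=[i]$ and examine $p=i-1,\dots,1$ in turn. Delete $p$ from $A$ if $h(A\setminus\{p\})\le h(A)+\tau$. This takes fewer than $n$ evaluations. The final set contains $i$ and has $h(A)\le n\tau$.

We claim that every minimizer $S$ containing $i$ contains the final set $A$. When $p$ is examined, $A$ consists of $[p]$ and the labels above $p$ that have been retained. By induction, the latter belong to $S$. If $p\notin S$, then
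$$A\setminus\{p\}=(A\cap S)\cup[p-1].$$
By (13) and (15), $h(A\setminus\{p\})\le h(A)+\tau$, so $p$ is deleted. This proves the claim.

The final set $A$ is not contained in $X$. Otherwise $X\cap[i]=(X\cap[i-1])\cup A$, and (15) would contradict (16). Choose $p\in A\setminus X$. Then every minimizer that contains block $i$ also contains block $p$.

Let $\chi$ and $\chi'$ belong to the present classes that contain blocks $i$ and $p$, and put $\varphi=\chi'-\chi$. We have just shown that $\varphi(\mathbf 1_S)\ge0$ for every minimizer. The first class lies inside $X_l$ and the second outside. The functions of the classes, evaluated at $x$, are nonincreasing along $I,C_1,\dots,C_k,O$, so $\varphi(x)\le0$. Finally, $\varphi$ could be constant only if the classes were $I$ and $O$, which would give $\varphi(\mathbf 1_S)=-1$. Thus $\varphi$ is a comparison.

## 3.3. Policy rule

Each round of the algorithm carries out the first applicable instruction below.

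1. If there are no free blocks, return $I$.
2. If a representative $i$ has $x_i\le0$ or $x_i\ge1$, use the comparison $y_i$ or $1-y_i$, respectively.
3. Otherwise compute the chain $X_l$ and the vector $g$.
   - If $g=0$, return $I$.
   - If $g\neq0$ and (14) fails, find a comparison as in Section 3.2 and use it.
   - If $g\neq0$ and (14) holds, insert the greedy cut.

By induction over the rounds, all cuts are valid and all minimizers remain admissible. The answer is correct in both cases where one is returned. With no free blocks, $I$ is the only admissible set. With $g=0$, the nonnegativity of (12) says that $I$ is best among the admissible sets.

## 3.4. Behavior over time

A comparison cut is inserted only if $\alpha\le N$. Its gradient has at most one positive and one negative entry, so $|a_j\cdot\mathbf 1_C|\le N$ for every set $C$.

Now consider a round in which a greedy cut is about to be inserted, and let $C=C_l$ be a free block. For an old greedy cut $j$, (12) gives
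$$h_j(X_l)-h_j(X_{l-1})=(g-g_j)\cdot\mathbf 1_C.$$
Since (14) holds and $h_j\ge0$, it follows that
$$\left|a_j\cdot\mathbf 1_C+\alpha_j\,g\cdot\mathbf 1_C\right|\le n^2N.\tag{17}$$
On the free blocks, all old greedy cuts thus point the same way, up to a bounded error. The first-order condition then prevents any of them from being large.

Indeed, take the inner product of (5) with $\mathbf 1_C$. By (9), (17), and the bound for comparison cuts,
$$|g\cdot\mathbf 1_C|\sum_{j\text{ greedy}}w_j\alpha_j\le\|x\|_1+n^2N\sum_jw_j\le3n^2N^2.$$
The splices have kept every $w_j\ge\frac12$, so $\alpha_j|g\cdot\mathbf 1_C|\le6n^2N^2$ for each greedy cut. Using (17) again, every old cut of either kind satisfies
$$|a_j\cdot\mathbf 1_C|\le7n^2N^2\le N^4.$$
Consequently, $\mathbf 1_C^\top H\mathbf 1_C\le n+N^9$.

The new scaled gradient $a$ is supported on the representatives, and its entry at the representative of $C$ is $a\cdot\mathbf 1_C$. By Cauchy–Schwarz,
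$$(a\cdot\mathbf 1_C)^2\le(a^\top H^{-1}a)\,(\mathbf 1_C^\top H\mathbf 1_C)\le N^{10}.$$
Every inserted cut therefore has $\|a_j\|_\infty\le N^5$. The diagonal entries of $H$ are at most $N^{12}$, and Hadamard's inequality gives
$$\ln\det H\le12n\ln N\le168\,nL,\tag{18}$$
where we have used $\ln N\le14L$.

If the $N$-th cut were ever inserted, (11) would give $\ln\det H\ge N/166-n>600\,nL$, contradicting (18). Hence fewer than $N$ cuts are inserted.

Every round except the last inserts a cut or removes a free block, so there are at most $N+n$ rounds. Each uses at most $3n$ evaluations. The total is $O(n^2\log n)$, as stated in Result 1.

# 4. Discussion

## 4.1. Comparison with earlier algorithms

Table 1 lists bounds that do not depend on the values of $f$.

*Table 1: Cost of submodular minimization, up to constant factors*

| Source | Evaluations | Other operations |
|---|---|---|
| Orlin (2009) | $n^5$ | $n^6$ |
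| Lee, Sidford, and Wong (2015) | $n^3\log^2n$ | $n^4\log^{O(1)}n$ |
| Jiang (2022) | $n^3\log\log n/\log n$ | polynomial |
| Jiang (2022) | $n^2\log n$ | exponential |
| Jiang, Lee, Song, and Zhang (2024) | $n^3\log n$ | $n^4\log n$ |
| Result 1 | $n^2\log n$ | $n^3\log^2n$ |

Lee, Sidford, and Wong run their cutting-plane method afresh in each phase. Jiang keeps a single potential, but must find short lattice vectors in order to reduce the dimension. We also keep a single potential, but need no lattice computation. If the old cuts agree with the new chain, their positive marginal utilities force them to be small. If one of them disagrees, it yields a cut with coefficients in $\{0,\pm1\}$. Such a cut cannot become large without revealing an equality.

## 4.2. Implementation

To complete the proof of Result 1, we count the other operations. We maintain $H^{-1}$ by the Sherman–Morrison formula. Each new cut and each splice is a rank-one change and costs $O(n^2)$. By (9), there are at most $N$ splices.

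Updating all slacks costs $O(nN)$ per round. The test (14) costs the same, using running sums along the chain. The eigenvalues of $H$ lie in $[1,nN^{12}]$, so scaling takes $O(\log n)$ doublings or halvings. All other work in a round is $O(n^2)$. The total is $O(nN^2)=O(n^3\log^2n)$.

Suppose now that $f$ is rational. We check that all numbers, in lowest terms, have size polynomial in $n$ and in the size of the values of $f$.

Each entry of each $a_j$ is a power of two with exponent $O(N)$, multiplied by $0$, by $\pm1$, or by a ratio of differences of values of $f$. By (4) and Cramer's rule, $H$, $H^{-1}$, and each step $\Delta$ have polynomial size. Each point $x$ is a sum of at most $N$ steps, so the points and slacks have polynomial size too. Finally, (2) reads $b_j\leftarrow2b_j-\frac32\nu$ and is applied at most $N$ times. The same conclusion therefore holds for $b_j$ and $w_j$. The algorithm is strongly polynomial, and Result 1 is proved.

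## 4.3. Implications for convex feasibility

For Result 2 we work in phases and carry only a simplex from one phase to the next. Enclosing simplices were used by Yamnitsky and Levin (1982), who replace the simplex after every cut and obtain a much slower reduction in volume.

For a simplex $T$ with barycentric coordinates $\beta_0,\dots,\beta_n$, let
$$d(T)=|\det(\nabla\beta_1,\dots,\nabla\beta_n)|=\frac1{n!\operatorname{vol}T}.$$
The Appendix describes a phase that starts from $T\supseteq K$ and uses at most $1080(n+1)$ queries, $O(n^3)$ operations, and $O(n^2)$ stored numbers. It either finds a point of $K$ or produces a simplex $T'\supseteq K$ with
$$d(T')\ge e^{2n}d(T).\tag{19}$$

We start from the simplex $\{y:y_i\ge-R\text{ for all }i,\ \sum_i(y_i+R)\le2nR\}$, which has $d=(2nR)^{-n}$.

Any simplex containing a ball with center $y_0$ and radius $r$ has $r\|\nabla\beta_j\|\le\beta_j(y_0)$ for all $j$. Hence $\sum_j\|\nabla\beta_j\|\le1/r$. Hadamard's inequality and the inequality of arithmetic and geometric means then give $d\le(nr)^{-n}$. By (19), at most $\frac12\ln(2R/r)$ phases can end without finding a point of $K$. This proves Result 2.

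# 5. Summary and Conclusions

We have carried the soft norm from a model of spending over to the constraints of a cutting-plane method. Quadratic pieces make each step cheap. Splicing keeps the marginal utilities positive, and the ratchet lets a simple budget limit the number of splices. Combined with a test of each new greedy chain against the old cuts, these properties give a strongly polynomial algorithm for submodular minimization with $O(n^2\log n)$ evaluations. They also give a deterministic method for convex feasibility with the optimal order of queries, at the ellipsoid method's cost per query.

The analysis has limitations. The constants are large, and we have not tried to reduce them. Result 2, unlike Result 1, is stated for exact real arithmetic. We also do not claim that $n^2\log n$ evaluations are necessary. The best lower bound known to us for deterministic algorithms is of order $n\log n$ (Chakrabarty, Graur, Jiang, and Sidford, 2022).

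# Appendix: One phase of the feasibility method

Let $T\supseteq K$ have barycentric coordinates $\beta_0,\dots,\beta_n$. We run the model with $\lambda=0$ and the initial constraints
$$z_j=\tfrac{n+1}2\beta_j,\qquad b_j=1,\qquad\mu_j=50,\qquad j=0,\dots,n.$$
Since $\sum_j\nabla\beta_j=0$, welfare is maximized at the centroid of $T$, where $z_j=w_j=\frac12$. Thus
$$W_0=\tfrac{75}4(n+1),\qquad\sqrt{\det H_0}\ge\left(\tfrac{\sqrt{50}}2(n+1)\right)^nd(T).$$

In each round we query the oracle at $x$ and stop if $x\in K$. Otherwise we insert the positive multiple of its answer that has $q=\frac1{35}$, so that $\pi=\frac1{36}$. After $1080(n+1)$ rounds, $\Pi=30(n+1)$.

By (5), the function $\sum_j\mu_jw_jz_j$ is a constant $B$. Every $z_j$ is nonconstant and nonnegative on $K$, and hence positive in the interior of $K$. Thus $B>0$. The right side of (7) equals $\frac{135}4(n+1)$, so (7) and (8) give
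$$B\le\tfrac{135}4(n+1),\qquad D\le360(n+1),\qquad\det H\ge e^{20n}\det H_0.$$

We next select $n$ of the $m=1081(n+1)$ vectors $v_j=\sqrt{\mu_j}\,a_j$. We do so by backward deletion, a standard device in subset selection (see Avron and Boutsidis, 2013).

Suppose that $m'>n$ vectors remain and that $G=\sum v_jv_j^\top$ is positive definite. The numbers $v_j^\top G^{-1}v_j$ sum to $n$. Deleting a vector for which this number is smallest multiplies $\det G$ by at least $1-n/m'$. We end with a set $J$ of $n$ indices such that
$$\left|\det(v_j)_{j\in J}\right|^2\ge\binom mn^{-1}\det H\ge(2162e)^{-n}\det H.$$

The $n$ functions $\mu_jw_jz_j/B$, for $j\in J$, have linearly independent gradients. Together with $\sum_{j\notin J}\mu_jw_jz_j/B$, they sum to one. These $n+1$ functions are therefore the barycentric coordinates of a simplex $T'$. All are nonnegative on $K$, so $K\subseteq T'$. Since $\sqrt{\mu_j}\,w_j\ge\frac12$,
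$$d(T')\ge\frac{\left|\det(v_j)_{j\in J}\right|}{(2B)^n}\ge\left(\frac{\sqrt{50}}{135}\cdot\frac{e^{10}}{\sqrt{2162e}}\right)^nd(T)\ge\left(\frac{e^{10}}{20\cdot77}\right)^nd(T).$$
Because $20\cdot77<e^8$, this proves (19).

It remains to count the work. Finding the centroid and $H_0^{-1}$ costs $O(n^3)$. There are $O(n)$ constraints, rounds, and splices, and each round or splice costs $O(n^2)$. The numbers $v_j^\top G^{-1}v_j$ cost $O(n^3)$ to compute at first. After each of the $O(n)$ deletions, the Sherman–Morrison formula updates all of them, and $G^{-1}$, in $O(n^2)$ operations. A phase thus takes $O(n^3)$ operations and stores $O(n^2)$ numbers.
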